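\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\title{\textbf{Sharp Hessian integrability for the Monge--Amp\`ere equation in every dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a strictly convex Alexandrov solution of $\det D^2u=f$ in a
domain of $\R^n$, $n\geq2$, with $\lambda\leq f\leq\lambda^{-1}$. We prove that
\[
 D^2u\in L^{P,\infty}_{\mathrm{loc}},\qquad P=\frac{1+\lambda}{1-\lambda}.
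\]
The exponent is optimal and does not depend on the dimension. The case
$n=2$ is a recent theorem of Lu, Yan, Yu and Zhou. We also prove a strong
$L^P$ estimate with an optimal weight that vanishes only at the two extreme
values of $f$; this is new in the plane as well. Both estimates hold up to
the boundary for the Dirichlet problem with $C^3$ data on a uniformly convex
domain. As a consequence, the exact range of Caffarelli's $W^{2,p}$ theorem
is $\|f-1\|_\infty<2p/(p^2+1)$.
\end{abstract}

\section{Introduction}

This paper concerns the second derivatives of convex solutions of
\begin{equation}\label{eq:MA}
 \det D^2u=f\quad\text{in }\Omega\subset\R^n,\qquad
 \lambda\leq f\leq\lambda^{-1},
\end{equation}
where $n\geq2$, $0<\lambda<1$, and $f$ is only measurable. By a solution we
mean an Alexandrov solution, so that the measure $\mu_u(E)=|\partial u(E)|$
equals $f\,dx$.

Caffarelli \cite{C1,C3} proved that strictly convex solutions are locally
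$C^{1,\alpha}$. He also showed \cite{C2} that they belong to
$W^{2,p}_{\mathrm{loc}}$ if $|f-1|\leq\eps(n,p)$, and Wang's examples
\cite{Wang} show that some such restriction is needed. For arbitrary
$\lambda$, the $W^{2,1}$ estimate is due to De Philippis and Figalli
\cite{DF}. It was improved to $W^{2,1+\eps}$, for a small
$\eps=\eps(n,\lambda)$, by De Philippis, Figalli and Savin \cite{DFS} and by
Schmidt \cite{Schmidt}. Strict convexity is automatic when $n=2$. It cannot
be omitted when $n\geq3$: Mooney \cite{Mooney} found solutions with
$f\equiv1$ that lie in no $W^{2,1+\eps}_{\mathrm{loc}}$.

The optimal exponent in the plane was determined by Lu, Yan, Yu and Zhou
\cite{LYYZ}, in answer to a question from \cite[Section~5.2]{DFSurvey}. They
proved that $D^2u\in L^{P,\infty}_{\mathrm{loc}}$ when $n=2$, where
\[
 P=\frac{1+\lambda}{1-\lambda},
\]
and that this cannot be improved. Their proof rests on a linear equation
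satisfied by the partial Legendre transform, which is special to two
dimensions. To our knowledge, the optimal exponent was not known for any
$n\geq3$.

We show that it is $P$ in every dimension. Our estimate also contains a
strong endpoint term. Put
\[
 W(f)=\min\{f,f^{-1}\}-\lambda\geq0,
\]
and, for a measurable set $E$,
\[
 [u]_E=\sup_{T>0}T^P|\{\Delta u>T\}\cap E|+\int_E W(f)\,(\Delta u)^P\,dx.
\]
This quantity is countably subadditive in $E$. We write
$\Omega_d=\{x\in\Omega:\dist(x,\partial\Omega)>d\}$.

\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $u$ be a strictly convex solution of \eqref{eq:MA} in
a convex open set $\Omega$. Then $u\in W^{2,p}_{\mathrm{loc}}(\Omega)$ for
$1\leq p<P$, and
\[
 D^2u\in L^{P,\infty}_{\mathrm{loc}}(\Omega),\qquad
 W(f)\,|D^2u|^P\in L^1_{\mathrm{loc}}(\Omega).
\]
If $B_1\subset\Omega\subset B_n$ and $u\in C(\overline\Omega)$ is a convex
solution vanishing on $\partial\Omega$, then
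\begin{equation}\label{eq:main}
 [u]_{\Omega_d}\leq C(n,\lambda,d)\qquad\text{for every }d>0.
\end{equation}
\end{theorem}

Thus $L^P$ integrability can fail only where $f$ approaches $\lambda$ or
$\lambda^{-1}$. Weighted endpoint estimates of this kind are known for
planar quasiconformal maps \cite{AN,AIPS}. Neither term of $[u]$ can be
improved.

\begin{theorem}\label{thm:sharp}
For every $n\geq2$ and $0<\lambda<1$ there is a strictly convex solution
$u\in C^1(\R^n)$ of \eqref{eq:MA}, equal to $|x|^2/2$ outside $Q=(0,1)^n$,
such that for some $c_0>0$ and all large $T$,
\[
 |\{\Delta u>T\}\cap Q|\geq c_0T^{-P},
 \qquad\text{and}\qquad
 \int_QW(f)^\theta(\Delta u)^P\,dx=\infty\quad(0\leq\theta<1).
\]
\end{theorem}

The construction is the planar one of \cite{LYYZ}, carried out in cubes and
with parameters chosen to detect the weight.

Combining Theorem~\ref{thm:main} with Savin's description of sections near
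the boundary \cite{Savin} gives a global estimate.

\begin{theorem}\label{thm:global}
Let $\Omega\subset\R^n$ be bounded and uniformly convex with $C^3$ boundary.
Let $u\in C(\overline\Omega)$ be a convex solution of \eqref{eq:MA} with
$u|_{\partial\Omega}\in C^3$. Then $[u]_\Omega\leq C$, where $C$ depends only
on $n$, $\lambda$, $\Omega$ and $\|u\|_{C^3(\partial\Omega)}$.
\end{theorem}

This is again optimal, as one sees by restricting the function in
Theorem~\ref{thm:sharp} to a large ball. We record two consequences of the
interior theory.

\begin{corollary}\label{cor:threshold}
Let $n\geq2$, $1<p<\infty$ and $0<f_-<f_+$. All strictly convex solutions of
$\det D^2u=f$ with $f_-\leq f\leq f_+$ belong to $W^{2,p}_{\mathrm{loc}}$ if
and only if
\[
 \frac{f_+}{f_-}<\Bigl(\frac{p+1}{p-1}\Bigr)^2.
\]
In particular, for $0<\eps<1$, the condition $|f-1|\leq\eps$ forces
$W^{2,p}_{\mathrm{loc}}$ regularity if and only if $\eps<2p/(p^2+1)$.
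\end{corollary}

\begin{corollary}\label{cor:OT}
Consider two probability densities on bounded convex domains in $\R^n$, both
with values in $[\rho_-,\rho_+]$, where $0<\rho_-<\rho_+$. The derivatives of
the Brenier map between them, and of its inverse, belong to
$L^{p,\infty}_{\mathrm{loc}}$ with $p=(\rho_++\rho_-)/(\rho_+-\rho_-)$.
\end{corollary}

Corollary~\ref{cor:OT} is an interior statement. We do not determine the
optimal exponent up to the boundary in the transport problem; see
\cite{SY,CT} for global estimates in that setting.

Let us outline the proof. Write $x=(x_1,y)$ and
$v(t,y)=\min_{x_1}\{u(x_1,y)-tx_1\}$. The functions
\[
 a=-v_{tt}=\frac1{u_{11}},\qquad c=\det D_y^2v=\frac f{u_{11}}
\]
are comparable, and we must estimate the set where they are small. We take
from \cite{LYYZ} the strategy of proving a quadratic truncation inequality
for $(a,c)$ and turning it into a differential inequality in the truncation
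level $s$. There the truncation inequality comes from the identity
$c_{tt}+a_{yy}=0$ and a convex envelope in $t$, an argument adapted from
Sz\'ekelyhidi. It is then localized by a Harnack inequality for adjoint
solutions. For $n\geq3$ the identity fails, and we replace both steps.

First, for each $t$ we take the largest convex function below $v(t,\cdot)$
whose Monge--Amp\`ere density is at least $s$, and we measure the energy
gained by this replacement. The key fact is that the gain behaves as a
convex functional of the obstacle. The first variation of such energies is
familiar from the work of Berman and Boucksom \cite{BB}; here we need the
second. It is a difference of two Dirichlet integrals with different
cofactor matrices, and we find its sign from the simplest case of
Alexandrov's inequality for mixed discriminants. Second, we localize
directly. Caffarelli's estimates make the localization errors smaller than
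the main terms by a power of $s$, and a finite iteration removes them
without loss at the endpoint.

The obstacle problem is studied in Section~\ref{sec:obstacle}, and the
truncation estimate is derived in Section~\ref{sec:local}.
Theorems~\ref{thm:main} and~\ref{thm:global} are proved in
Section~\ref{sec:proof}, Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp},
and the corollaries in Section~\ref{sec:applications}. We use the basic
theory of Alexandrov solutions (comparison, solvability, weak continuity of
$\mu_u$, interior regularity) as presented in \cite{Figalli,Gutierrez}.

\section{An energy inequality for the obstacle problem}\label{sec:obstacle}

Let $m\geq1$ and $B=B_r\subset\R^m$, with $r\leq1$. Fix a positive function
$\sigma\in C^\infty(\overline B)$. Given $v\in C^\infty(\overline B)$ with
$D^2v>0$, let $\mathcal F(v)$ be the family of convex functions $z\leq v$ on
$B$ with $\mu_z\geq\sigma\,dy$, or equivalently with $\det D^2z\geq\sigma$
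almost everywhere. Set
\[
 w=\sup\mathcal F(v),\qquad \omega=v-w,\qquad N=\{\omega>0\}.
\]
The family contains $v+\frac12(\max\sigma)^{1/m}(|y|^2-1)$, so
\begin{equation}\label{eq:rough}
 0\leq\omega\leq\tfrac12(\max\sigma)^{1/m}.
\end{equation}
It is closed under maxima and locally uniform limits, so $w\in\mathcal F(v)$.
Perron replacement in small balls gives $\mu_w=\sigma\,dy$ in $N$.

The following regularity is of a standard kind (compare \cite{Lee}). We use
it only qualitatively.

\begin{lemma}\label{lem:regularity}
Suppose $N\Subset B$. Then $w\in C^{1,1}(\overline B)$ is uniformly convex,
and $w$ is smooth in $N$ with $\det D^2w=\sigma$ there. Almost everywhere in
$B\setminus N$ we have $D^2w=D^2v$ and $\det D^2v\geq\sigma$. Moreover,
\begin{equation}\label{eq:mass}
 \int_N(\det D^2v-\sigma)\,dy=0.
\end{equation}
\end{lemma}

\begin{proof}
Choose a ball $B'$ with $N\Subset B'\Subset B$. For small $e\neq0$, put
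\[
 z(y)=\tfrac12\bigl(w(y+e)+w(y-e)\bigr)+M|e|^2(|y|^2-2),
 \qquad y\in\overline{B'}.
\]
Take $M$ large in terms of the $C^2$ norms of $v$ and $\sigma^{1/m}$. Then
$z<v$, and $\det D^2z\geq\sigma$ by Minkowski's determinant inequality. Since
$w=v$ near $\partial B'$, the function equal to $\max\{z,w\}$ in $B'$ and to
$w$ elsewhere belongs to $\mathcal F(v)$. Hence $z\leq w$, and the second
differences of $w$ are at most $4M|e|^2$. This proves $w\in C^{1,1}$.

Uniform convexity now follows from $\det D^2w\geq\min\sigma$, and smoothness
in $N$ from interior regularity. The Hessian of $\omega\in C^{1,1}$ vanishes
almost everywhere on $\{\omega=0\}$. Finally,
$\int_B\det D^2v=\int_B\det D^2w$ because $v=w$ near $\partial B$, which gives
\eqref{eq:mass}.
\end{proof}

Recall that the cofactor matrix of a Hessian is symmetric and divergence
free. The next lemma compares the Dirichlet integrals associated with $w$
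and $v$. It is trivial for $m=1$, when both cofactor matrices equal $1$.

\begin{lemma}\label{lem:dirichlet}
Suppose $N\Subset B$. For every $\phi\in C^\infty(\overline B)$,
\[
 \inf_{\xi\in C_c^\infty(N)}\int_N(\cof D^2w)\nabla(\phi+\xi)\cdot\nabla(\phi+\xi)
 \leq\int_N(\cof D^2v)\nabla\phi\cdot\nabla\phi.
\]
\end{lemma}

\begin{proof}
For $0\leq\tau\leq1$, let $g_\tau=w+\tau\omega$ and $V_\tau=\cof D^2g_\tau$.
These matrices are bounded, uniformly elliptic, and smooth in $N$. Define
\[
 \mathcal E(\tau)=\min_{\psi\in\phi+H^1_0(N)}\int_NV_\tau\nabla\psi\cdot\nabla\psi.
\]
It suffices to prove $\mathcal E(0)\leq\mathcal E(1)$.

Fix $\tau$, and let $\psi$ be the minimizer. It is smooth in $N$ and solves
$V_\tau:D^2\psi=0$. For $\xi\in C^\infty(N)$, set
\[
 L[\xi]=\frac d{d\eps}\Big|_{\eps=0}\cof(D^2g_\tau+\eps D^2\xi).
\]
This matrix field is symmetric and divergence free. The expression
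$L[\xi]:D^2\xi'$ is the second differential of the determinant, so it is
symmetric in $\xi$ and $\xi'$. The matrix
$Y=(D^2g_\tau)^{-1/2}D^2\psi\,(D^2g_\tau)^{-1/2}$ has zero trace, and therefore
\[
 L[\psi]:D^2\psi=\det D^2g_\tau\,\bigl((\tr Y)^2-\tr Y^2\bigr)\leq0.
\]
For $0\leq\xi\in C_c^\infty(N)$, integration by parts now gives
\begin{equation}\label{eq:sign}
\begin{aligned}
 \int_NL[\xi]\nabla\psi\cdot\nabla\psi
 &=-\int_N\psi\,L[\xi]:D^2\psi=-\int_N\psi\,L[\psi]:D^2\xi\\
 &=-\int_N\xi\,L[\psi]:D^2\psi\geq0.
\end{aligned}
\end{equation}

We claim that \eqref{eq:sign} is still nonnegative for $\xi=\omega$. Let
$\Theta\geq0$ be smooth, vanish on $[0,1]$, and equal the identity on
$[2,\infty)$. Then $\xi_\eps=\eps\Theta(\omega/\eps)$ belongs to
$C_c^\infty(N)$, and
\[
 D^2\xi_\eps=\Theta'(\omega/\eps)D^2\omega
 +\eps^{-1}\Theta''(\omega/\eps)\nabla\omega\otimes\nabla\omega.
\]
Since $\omega\geq0$ is $C^{1,1}$ with compact support,
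$|\nabla\omega|^2\leq C\omega$. Thus $D^2\xi_\eps\to D^2\omega$ boundedly and
pointwise in $N$. As $\nabla\psi\in L^2(N)$, dominated convergence proves the
claim.

Now $L[\omega]=\partial_\tau V_\tau$, and $V_\tau$ is a polynomial in $\tau$
with bounded coefficients. Using $\psi$ as a competitor at $\tau-\delta$, we
obtain $\mathcal E(\tau-\delta)\leq\mathcal E(\tau)+C\delta^2$. The constant is
independent of $\tau$, because $\|\nabla\psi\|_2$ is uniformly bounded.
Summing over a partition of $[0,1]$ with mesh $\delta\to0$ gives
$\mathcal E(0)\leq\mathcal E(1)$.
\end{proof}

We now let the obstacle depend on a parameter, keeping $\sigma$ fixed.

\begin{proposition}\label{prop:energy}
Let $v(t,y)$ be smooth on $(-r,r)\times\overline B$ with $D_y^2v>0$, and put
$c=\det D_y^2v$. Let $w^t,\omega^t,N^t$ correspond to the obstacle
$v^t=v(t,\cdot)$. Suppose that all $N^t$ lie in one compact subset of $B$.
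Then
\[
 H(t)=\int_{N^t}v_{tt}\,(\sigma-c)\,dy
\]
is continuous, and there is a continuous function $\mathcal D$ on $(-r,r)$
such that
\begin{equation}\label{eq:energy}
 0\leq\mathcal D(t)\leq\int_B\omega^t(\sigma-c)\,dy,\qquad
 \mathcal D''\geq H\quad\text{in the sense of distributions}.
\end{equation}
\end{proposition}

\begin{proof}
For convex $z,g\in C^{1,1}(\overline B)$ that coincide near $\partial B$, put
$g_\tau=z+\tau(g-z)$ and
\[
 G(z,g)=\int_B(g-z)\,\sigma-\int_0^1\!\!\int_B(g-z)\det D^2g_\tau\,dy\,d\tau.
\]
Suppose that $z$ and $g$ depend smoothly on a parameter, with $g-z$ supported
in a fixed compact subset of $B$. Denote derivatives in the parameter by
dots. Two integrations by parts show that the derivative of the double
integral is
$\int_0^1\partial_\tau\bigl(\int_B\dot g_\tau\det D^2g_\tau\bigr)\,d\tau$.
Hence
\begin{align}
 \dot G&=\int_B\bigl[\dot z(\det D^2z-\sigma)-\dot g(\det D^2g-\sigma)\bigr],
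 \label{eq:first}\\
 \ddot G&=\int_B\bigl[\ddot z(\det D^2z-\sigma)-\ddot g(\det D^2g-\sigma)\bigr]\notag\\
 &\quad+\int_B\bigl[(\cof D^2g)\nabla\dot g\cdot\nabla\dot g
 -(\cof D^2z)\nabla\dot z\cdot\nabla\dot z\bigr].\label{eq:second}
\end{align}
Boundary terms cancel since $z=g$ near $\partial B$. The integrations by parts
are valid in $C^{1,1}$, where cofactor matrices are bounded and weakly
divergence free.

Let $\mathcal A^t$ be the convex set of convex $C^{1,1}$ functions $z\leq v^t$
that equal $v^t$ near $\partial B$. By \eqref{eq:second}, $G(\cdot,v^t)$ is
concave on $\mathcal A^t$. By \eqref{eq:first} and
Lemma~\ref{lem:regularity}, its derivative at $w^t$ in the direction $z-w^t$,
for $z\in\mathcal A^t$, is
\[
 \int_{B\setminus N^t}(z-v^t)(c-\sigma)\leq0.
\]
Consequently,
\[
 \mathcal D(t):=G(w^t,v^t)=\max_{z\in\mathcal A^t}G(z,v^t).
\]
Since $G(v^t,v^t)=0$, we have $\mathcal D\geq0$. Concavity and
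\eqref{eq:first} at $z=v^t$ give the upper bound in \eqref{eq:energy}.

The definition of the envelope implies
$\|w^t-w^{t'}\|_\infty\leq\|v^t-v^{t'}\|_\infty$. Also,
$H(t)=\int_Bv_{tt}(\det D^2w^t-c)$, and the integrand is supported in a fixed
compact set. Weak continuity of Monge--Amp\`ere measures therefore shows that
$H$ and $\mathcal D$ are continuous.

Fix $t$ and $\xi\in C_c^\infty(N^t)$, and consider
\[
 z_\eps=v^{t+\eps}-\omega^t+\eps\xi.
\]
For small $|\eps|$, this function is convex because $w^t$ is uniformly convex.
It lies below $v^{t+\eps}$ because $\omega^t$ has a positive minimum on the
support of $\xi$. Thus $\mathcal D(t+\eps)\geq G(z_\eps,v^{t+\eps})$, with
equality at $\eps=0$. Write $\phi=v_t(t,\cdot)$. At $\eps=0$ we have
$\dot z=\phi+\xi$ and $\ddot z=v_{tt}$, and the integrands in
\eqref{eq:second} vanish almost everywhere outside $N^t$. It follows that
\begin{multline*}
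 \liminf_{\eps\to0}\frac{\mathcal D(t+\eps)+\mathcal D(t-\eps)-2\mathcal D(t)}{\eps^2}\\
 \geq H(t)+\int_{N^t}\bigl[(\cof D^2v^t)\nabla\phi\cdot\nabla\phi
 -(\cof D^2w^t)\nabla(\phi+\xi)\cdot\nabla(\phi+\xi)\bigr].
\end{multline*}
Take the supremum over $\xi$. By Lemma~\ref{lem:dirichlet}, the left-hand
side is at least $H(t)$. A continuous function whose lower symmetric second
derivative is everywhere nonnegative is convex. Applying this to $\mathcal D$
minus a second primitive of $H$ proves $\mathcal D''\geq H$.
\end{proof}

\section{A local truncation estimate}\label{sec:local}

Write $Z_\rho=(-\rho,\rho)\times B_\rho\subset\R\times\R^m$. In this section
$v$ is smooth on $\overline{Z_r}$, with $r\leq1$ and $D_y^2v>0$, and
\begin{equation}\label{eq:ratio}
 a=-v_{tt}>0,\qquad c=\det D_y^2v,\qquad\lambda\leq c/a\leq\lambda^{-1}.
\end{equation}
Set $k=\min\{a,c\}$ and $K=\max\{a,c\}$, so that $\lambda K\leq k$.

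For $(t,y_0)\in Z_r$, let $\ell$ be the tangent affine function of
$v(t,\cdot)$ at $y_0$, and put
\[
 \Sigma_h(t,y_0)=\{y\in B_r:v(t,y)<\ell(y)+h\}.
\]
We assume that, for some $\Lambda\geq1$ and $\beta,\kappa\in(0,1)$, all these
sections satisfy
\begin{equation}\label{eq:sections}
 \Sigma_h(t,y_0)\subset B_{\Lambda h^\beta}(y_0),\qquad
 |\Sigma_h(t,y_0)|^2\leq\Lambda h^{m-\kappa}\qquad(0<h\leq1).
\end{equation}
Let $\gamma=\min\{\beta/m,\ \kappa^{-1}-1\}\in(0,1)$. Constants in this section
depend only on $m,\lambda,r,\Lambda,\beta,\kappa$ and on the radii that appear.

\begin{lemma}\label{lem:truncation}
Let $0<r_1<r_2\leq r$. There are constants $C$ and $s_0\in(0,1)$, and a
function $\chi$ with $\mathbf 1_{Z_{r_1}}\leq\chi\leq\mathbf 1_{Z_{r_2}}$, such that
\begin{equation}\label{eq:truncation}
 \int\chi\,(s-k)_+(s-K)\,dt\,dy\leq Cs^{2+\gamma}\,|\{k<s\}\cap Z_{r_2}|
 \qquad(0<s\leq s_0).
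\end{equation}
\end{lemma}

\begin{proof}
Let $r_3=(r_1+r_2)/2$, and choose $s_0$ with $r_3+2\Lambda s_0^\gamma<r_2$. Fix
$s\leq s_0$ and $\rho\in[r_1,r_3]$. Put
$\eps=\min\{s,2^{-m}\min_{\overline{Z_r}}c\}$, and choose a smooth function
$\sigma(y)$ with
\[
 \eps\leq\sigma\leq s,\qquad\sigma=s\ \text{ in }B_\rho,\qquad
 \sigma=\eps\ \text{ outside }B_{\rho+s}.
\]
Consider the obstacle problems of Section~\ref{sec:obstacle} in $B=B_r$. We
omit the superscript $t$.

\emph{Step 1: location of the noncontact set.} We claim that
\begin{equation}\label{eq:location}
 N\subset B_{\rho'},\qquad\rho'=\rho+2\Lambda s^\gamma<r_2.
\end{equation}
Let $y_0\in B_r\setminus B_{\rho'}$, let $\ell$ be the tangent function at
$y_0$, and put $z=(v+\ell)/2\leq v$. Wherever $z>w$, \eqref{eq:rough} gives
$v-\ell<2\omega\leq s^{1/m}$. By \eqref{eq:sections}, the set $\{z>w\}$ lies
within distance $\Lambda s^\gamma$ of $y_0$, hence outside $B_{\rho+s}$. On this
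set $\det D^2z=2^{-m}c\geq\sigma$. Thus $\max\{z,w\}\in\mathcal F(v)$, and
$w(y_0)\geq z(y_0)=v(y_0)$. This proves \eqref{eq:location}. In particular,
Lemma~\ref{lem:regularity} and Proposition~\ref{prop:energy} apply.

\emph{Step 2: size of the energy.} Suppose that $h=\max\omega$ is positive,
and let it be attained at $y_0$. Then $\nabla w(y_0)=\nabla v(y_0)$. With
$\ell$ as above, the function $w-\ell$ has minimum $-h$. The convex set
$O=\{w<\ell\}$ is contained in $N$, so $\det D^2w\leq s$ in $O$ and $w=\ell$ on
$\partial O$. Comparison with a paraboloid on an ellipsoid containing $O$, of
volume at most $m^m|O|$, gives $h^m\leq Cs|O|^2$.

In $O$ we have $v-\ell<\omega\leq h$, so $O\subset\Sigma_h(t,y_0)$. By
\eqref{eq:sections}, $h^m\leq Csh^{m-\kappa}$, and hence
$h\leq Cs^{1/\kappa}\leq Cs^{1+\gamma}$. The first part of \eqref{eq:energy}
now yields
\begin{equation}\label{eq:Dsmall}
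 0\leq\mathcal D(t)\leq Cs^{2+\gamma}\,|\{y\in B_{r_2}:k(t,y)<s\}|.
\end{equation}

\emph{Step 3: a lower bound for $H$.} By \eqref{eq:mass},
\[
 H(t)=\int_Na\,(c-\sigma)\,dy=\int_N(a-s)(c-\sigma)\,dy.
\]
Almost everywhere in $B_\rho$, where $\sigma=s$, we have
\[
 \mathbf 1_N\,(a-s)(c-s)\geq(s-k)_+(s-K).
\]
Indeed, if $k\geq s$, the left side is nonnegative and the right side
vanishes. If $k<s$, the right side equals $(a-s)(c-s)$, so there is equality
on $N$. Outside $N$ we have $c\geq s$ almost everywhere, and the right side is
then nonpositive.

In $N\setminus B_\rho$, the product $(a-s)(c-\sigma)$ is nonnegative if
$k\geq s$. If $k<s$, then $K\leq s/\lambda$, and the product is at least
$-\lambda^{-2}s^2$. Therefore
\begin{equation}\label{eq:Hlower}
 H(t)\geq\int_{B_\rho}(s-k)_+(s-K)\,dy
 -\lambda^{-2}s^2\,|\{y\in B_{\rho'}\setminus B_\rho:k(t,y)<s\}|.
\end{equation}

\emph{Step 4: averaging.} Fix $\zeta\in C_c^\infty(-r_2,r_2)$ with
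$0\leq\zeta\leq1$ and $\zeta=1$ on $[-r_1,r_1]$. Proposition~\ref{prop:energy}
gives $\int\zeta H\leq\int\zeta''\mathcal D$. Together with \eqref{eq:Dsmall}
and \eqref{eq:Hlower}, this shows that
\[
 \int\zeta\,\mathbf 1_{B_\rho}(s-k)_+(s-K)\,dt\,dy
 \leq Cs^2\int_{\{k<s\}\cap Z_{r_2}}
 \bigl(s^\gamma+\mathbf 1_{\{\rho\leq|y|<\rho+2\Lambda s^\gamma\}}\bigr)\,dt\,dy.
\]
Average over $\rho\in[r_1,r_3]$. The last indicator has average at most
$Cs^\gamma$ at every point. We obtain \eqref{eq:truncation} with
\[
 \chi(t,y)=\frac{\zeta(t)}{r_3-r_1}\int_{r_1}^{r_3}\mathbf 1_{B_\rho}(y)\,d\rho.
 \qedhere
\]
\end{proof}

The next proof begins with the differential inequality of
\cite[Section~2]{LYYZ}. We retain a nonnegative term that is discarded there,
and we remove the error term by iteration.

\begin{proposition}\label{prop:tail}
Under \eqref{eq:ratio} and \eqref{eq:sections},
\begin{equation}\label{eq:tail}
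 |\{k<s\}\cap Z_{r/2}|\leq Cs^{P-1}\quad(s>0),\qquad
 \int_{Z_{r/2}}(k-\lambda K)\,k^{-P}\,dt\,dy\leq C.
\end{equation}
\end{proposition}

\begin{proof}
Take $r_1,r_2,\chi,s_0$ as in Lemma~\ref{lem:truncation}, and define
\[
 I(s)=\int\chi\,(s-k)_+^2,\qquad
 R(s)=\int\chi\,(s-k)_+(k-\lambda K)\geq0,\qquad
 M_\rho(s)=|\{k<s\}\cap Z_\rho|.
\]
We have
\[
 \lambda(s-K)=(s-k)-(1-\lambda)s+(k-\lambda K),\qquad
 \frac{1-\lambda}2=\frac1{P+1}.
\]
Thus \eqref{eq:truncation} reads
\[
 I(s)-\frac{sI'(s)}{P+1}+R(s)\leq Cs^{2+\gamma}M_{r_2}(s).
\]
Multiply by $(P+1)s^{-P-2}$ and integrate. Since $I(s_0)\leq|Z_r|$, we get
\begin{equation}\label{eq:ode}
 \frac{I(s)}{s^{P+1}}+\int_s^{s_0}\frac{R(\tau)}{\tau^{P+2}}\,d\tau
 \leq C+C\int_s^{s_0}\tau^{\gamma-P}M_{r_2}(\tau)\,d\tau
 \qquad(0<s\leq s_0).
\end{equation}

Suppose that $M_{r_2}(s)\leq Cs^q$ for all $s>0$, where $0\leq q\leq P-1$. Put
$q'=\min\{q+\gamma/2,P-1\}$. For $s\leq\tau\leq1$,
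\[
 \tau^{\gamma-P+q}\leq s^{q'-P+1}\,\tau^{\gamma/2-1},
\]
so the right side of \eqref{eq:ode} is at most $Cs^{q'-P+1}$. Hence
$I(s)\leq Cs^{q'+2}$. Since $s^2M_{r_1}(s)\leq I(2s)$, we obtain
$M_{r_1}(s)\leq Cs^{q'}$ for $s\leq s_0/2$. For larger $s$ this bound is
trivial.

Start with $q=0$ and $r_2=r$, and repeat the argument along the radii
$r/2+2^{-j-1}r$. After finitely many steps $q'=P-1$, which proves the first
estimate in \eqref{eq:tail}.

At that last step the right side of \eqref{eq:ode} is bounded. Letting
$s\to0$ gives $\int_0^{s_0}\tau^{-P-2}R(\tau)\,d\tau\leq C$. Where
$k\leq s_0/2$, we have
\[
 \int_0^{s_0}\tau^{-P-2}(\tau-k)_+\,d\tau\geq C^{-1}k^{-P}.
\]
Where $k>s_0/2$, we have $(k-\lambda K)k^{-P}\leq k^{1-P}\leq C$. The second
estimate follows by Fubini's theorem.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:global}}\label{sec:proof}

Denote by $\ell_{x^0}$ the tangent affine function of $u$ at $x^0$, and put
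$S_h(x^0)=\{x\in\Omega:u(x)<\ell_{x^0}(x)+h\}$.

Suppose first that $B_1\subset\Omega\subset B_n$ and $u=0$ on $\partial\Omega$.
We use Caffarelli's estimates \cite{C1,C3} in the following form; see
\cite[Chapter~4]{Figalli} or \cite{Gutierrez}. The solution is strictly
convex. For $0<d<1$ there are $\alpha,\beta\in(0,1)$ and $C$, depending only
on $n,\lambda,d$, such that $\|u\|_{C^{1,\alpha}(\Omega_{d/2})}\leq C$ and
\begin{equation}\label{eq:caffarelli}
 C^{-1}|x-x^0|^{1/\beta}\leq u(x)-\ell_{x^0}(x)\leq C|x-x^0|^{1+\alpha},
 \qquad|S_h(x^0)|\leq Ch^{n/2},
\end{equation}
for all $x^0\in\Omega_{d/2}$, $x\in\Omega$ and $h>0$.

\subsection{Smooth solutions}

Assume in addition that $u$ is smooth in $\Omega$. Fix a point of $\Omega_d$,
translate it to the origin, and subtract the tangent function there. Write
$x=(x_1,y)\in\R\times\R^m$, with $m=n-1$, and define
\[
 v(t,y)=\min_{|x_1|\leq d/4}\{u(x_1,y)-tx_1\},\qquad(t,y)\in\overline{Z_r}.
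\]
Choose $r=r(n,\lambda,d)\leq d/8$ small. By \eqref{eq:caffarelli}, the
expression in braces is larger at $x_1=\pm d/4$ than at $x_1=0$. The minimum
is therefore attained at a unique interior point $X(t,y)$, characterized by
$u_1(X,y)=t$. The map $\Psi(t,y)=(X(t,y),y)$ is a diffeomorphism onto a subset
of $\Omega_{d/2}$, and $v$ is smooth. We have
\[
 v_t=-X,\qquad\nabla_yv=\nabla_yu,\qquad
 D_y^2v=D_y^2u-\frac{\nabla_yu_1\otimes\nabla_yu_1}{u_{11}}>0.
\]
By the Schur complement formula,
\begin{equation}\label{eq:legendre}
 a=\frac1{u_{11}},\qquad c=\frac f{u_{11}},\qquad dx=a\,dt\,dy.
\end{equation}
Thus \eqref{eq:ratio} holds.

We next check \eqref{eq:sections}. If $x^0=\Psi(t,y_0)$ and $x=\Psi(t,y)$, then
\[
 v(t,y)-v(t,y_0)-\nabla_yv(t,y_0)\cdot(y-y_0)=u(x)-\ell_{x^0}(x).
\]
Hence $\Sigma_h(t,y_0)$ is contained in the projection $\pi S_h(x^0)$ of
$S_h(x^0)$ along $e_1$. The lower bound in \eqref{eq:caffarelli} gives the
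first condition in \eqref{eq:sections}.

For $h\leq1$, the upper bound shows that $S_h(x^0)$ contains a segment
parallel to $e_1$ of length $l\geq C^{-1}h^{1/(1+\alpha)}$. The Steiner
symmetral of $S_h(x^0)$ in this direction contains a double cone of height
$l$ over $\pi S_h(x^0)$. Thus $l\,|\pi S_h(x^0)|\leq n|S_h(x^0)|$, and
\[
 |\Sigma_h(t,y_0)|^2\leq Ch^{n-2/(1+\alpha)}=Ch^{m-\kappa},\qquad
 \kappa=\frac{1-\alpha}{1+\alpha}.
\]
So Proposition~\ref{prop:tail} applies, with constants depending only on
$n,\lambda,d$.

By the $C^{1,\alpha}$ bound, $\Psi(Z_{r/2})$ contains a ball $B_{r'}$ with
$r'=r'(n,\lambda,d)>0$. From \eqref{eq:legendre} and \eqref{eq:tail},
\[
 |\{u_{11}>T\}\cap B_{r'}|
 \leq\int_{Z_{r/2}\cap\{a<1/T\}}a\,dt\,dy\leq CT^{-P}.
\]
Moreover, $k-\lambda K=KW(f)\geq aW(f)$ and $k\leq a$. Hence
\[
 \int_{B_{r'}}W(f)\,u_{11}^P\,dx
 \leq\int_{Z_{r/2}}W(f)\,a^{1-P}\,dt\,dy
 \leq\int_{Z_{r/2}}(k-\lambda K)k^{-P}\,dt\,dy\leq C.
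\]
The same bounds hold for every $u_{ii}$. Covering $\Omega_d$ by a bounded
number of such balls proves \eqref{eq:main} for smooth solutions.

\subsection{Alexandrov solutions}

Choose $f_j\in C^\infty(\R^n)$ with values in $[\lambda,\lambda^{-1}]$ such that
$f_j\to f$ almost everywhere in $\Omega$. Let $u_j$ solve $\det D^2u_j=f_j$ in
$\Omega$ with zero boundary values. These functions are strictly convex,
hence smooth in $\Omega$, and they converge uniformly to $u$.

We have shown that $[u_j]_{\Omega_d}\leq C$. Since
$0\leq D^2u_j\leq(\Delta u_j)\,\mathrm{Id}$, the Hessians are bounded in
$L^p(\Omega_d)$ for $1<p<P$. Thus $u\in W^{2,p}(\Omega_d)$, and
$\Delta u_j\rightharpoonup\Delta u$ weakly in $L^p(\Omega_d)$. For measurable
$E\subset\Omega_d$,
\[
 \int_E\Delta u=\lim_j\int_E\Delta u_j
 \leq\int_0^\infty\min\{|E|,CT^{-P}\}\,dT\leq C|E|^{1-1/P}.
\]
Taking $E=\{\Delta u>T\}\cap\Omega_d$ gives $T^P|E|\leq C$.

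Next, $W(f_j)^{1/P}\to W(f)^{1/P}$ boundedly almost everywhere. The functions
$W(f_j)^{1/P}\Delta u_j$ therefore converge weakly in $L^p(\Omega_d)$ to
$W(f)^{1/P}\Delta u$. They are bounded in $L^P(\Omega_d)$, so the limit
satisfies the same bound. This proves \eqref{eq:main}.

Now let $u$ be any solution, and let $S=S_h(x^0)$ be a bounded section with
$u=\ell_{x^0}+h$ on $\partial S$. Suppose that $S$ contains a ball of radius
$R_1$ and is contained in a ball of radius $R_2$. We claim that
\begin{equation}\label{eq:scaled}
 [u]_{S_{h/2}(x^0)}\leq C(n,\lambda)\,(R_2/R_1)^{2P}\,|S|.
\end{equation}
By John's lemma, there is an affine map $x\mapsto Ax+b$ taking $S$ to a set
between $B_1$ and $B_n$. Define
\[
 \widetilde u(Ax+b)=|\det A|^{2/n}\bigl(u(x)-\ell_{x^0}(x)-h\bigr).
\]
This is a normalized solution whose density at $Ax+b$ is $f(x)$. On the image
of $S_{h/2}(x^0)$ we have
$|\widetilde u|\geq\frac12\max|\widetilde u|\geq C^{-1}$. By Alexandrov's
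maximum principle, that image stays at distance at least $d(n,\lambda)$ from
the boundary. Finally,
\[
 \Delta u(x)\leq\|A\|^2\|A^{-1}\|^2\,\Delta\widetilde u(Ax+b),\qquad
 \|A\|\,\|A^{-1}\|\leq nR_2/R_1,\qquad|\det A|^{-1}\leq C|S|.
\]
So \eqref{eq:scaled} follows from \eqref{eq:main}. If $u$ is strictly convex,
every point is the center of a compactly contained section. This completes
the proof of Theorem~\ref{thm:main}.\qed

\subsection{Estimates up to the boundary}

Assume the hypotheses of Theorem~\ref{thm:global}. We use the following
facts from \cite{Savin}; see the discussion before Corollary~1.4, the proof
of Lemma~2.2, and Lemma~2.3 there. They involve $f$ only through its upper
and lower bounds. The function $u$ is Lipschitz and strictly convex. There
are positive constants $\delta,h_0,C$, depending only on the data, and
maximal interior sections $S_i=S_{h_i}(x^i)\subset\Omega$, such that:
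\begin{enumerate}
\item the sets $S_{h_i/2}(x^i)$ cover $\Omega$, and the sets
$S_{\delta h_i}(x^i)$ are pairwise disjoint;
\item if $h_i\leq h_0$, then $S_i$ lies within distance $Ch_i^{1/2}$ of
$\partial\Omega$, contains a ball of radius $C^{-1}h_i^{1/2}/|\log h_i|$, and
is contained in a ball of radius $Ch_i^{1/2}|\log h_i|$.
\end{enumerate}

By convexity, $|S_i|\leq\delta^{-n}|S_{\delta h_i}(x^i)|$. The sections with
$h_i>h_0$ thus have bounded total volume, and each contains a ball of fixed
radius because $u$ is Lipschitz. Among the others, those with
$2^{-j-1}<h_i\leq2^{-j}$ have total volume at most $C2^{-j/2}$. Summing
\eqref{eq:scaled} gives
\[
 [u]_\Omega\leq C+C\sum_{j\geq1}j^{4P}2^{-j/2}<\infty,
\]
which proves Theorem~\ref{thm:global}.\qed

\section{Sharpness}\label{sec:sharp}

We prove Theorem~\ref{thm:sharp} with the two rank-one splittings of
\cite[Section~5]{LYYZ}. That construction follows the method of Faraco
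\cite{Faraco} and of Astala, Faraco and Sz\'ekelyhidi \cite{AFS}.

\subsection{The splittings}

Suppose that $D^2u=M$ on a cube, and that $M=\theta M_++(1-\theta)M_-$, where
$0<\theta<1$ and $M_+-M_-$ is a multiple of $e_i\otimes e_i$. Choose a smooth
periodic function $\varphi$ such that $M+\varphi''e_i\otimes e_i$ stays on the
segment $[M_-,M_+]$ and equals $M_+$ and $M_-$ on intervals filling nearly the
fractions $\theta$ and $1-\theta$ of a period. Let $0\leq\eta\leq1$ be a cutoff
in the cube that equals $1$ on most of it. Adding
$\nu^{-2}\eta(x)\varphi(\nu x_i)$ to $u$ changes the Hessian to
\[
 M+\eta\,\varphi''(\nu x_i)\,e_i\otimes e_i+O(\nu^{-1}).
\]
For large $\nu$, the perturbation is arbitrarily small in $C^1$, and the new
Hessian is arbitrarily close to the segment. It equals $M_+$ on a finite
union of open cubes with disjoint closures, whose relative volume can be made
arbitrarily close to $\theta$.

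Write $A(p,q)=\diag(p,q,1,\dots,1)$. For $j\geq j_0$, with $j_0$ large, set
\[
 t_j=\frac j{j_0},\qquad
 \delta_j=\frac1{(\log j)(\log\log j)^2},\qquad
 \tau_j=\lambda+2\delta_j.
\]
First split $A(t_j,t_j^{-1})$ between $A(\tau_jt_j,t_j^{-1})$ and
$A(t_{j+1},t_j^{-1})$. Then split the latter between
$A(t_{j+1},(\tau_jt_{j+1})^{-1})$ and $A(t_{j+1},t_{j+1}^{-1})$. On both
segments the matrices are positive definite, the determinant lies in
$[\tau_j,\tau_j^{-1}]$, and the first entry is at least $\tau_jt_j$. With
$s_j=(j+1)/j$, the total weight of $A(t_{j+1},t_{j+1}^{-1})$ is
\begin{equation}\label{eq:weight}
 \vartheta_j=\frac{1-\tau_j}{s_j-\tau_j}\cdot\frac{1-\tau_js_j}{1-\tau_j}
 =1-\frac{1+\tau_j}{j(1-\tau_j)+1}
 =1-\frac Pj+O\Bigl(\frac{\delta_j}j\Bigr).
\end{equation}

\subsection{The limit}

Start from $u_{j_0}=|x|^2/2$ and $E_{j_0}=Q$, and realize the two splittings
at each stage. We obtain smooth functions $u_j$ and finite unions of open
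cubes $E_{j+1}\Subset E_j$ such that $D^2u_j=A(t_j,t_j^{-1})$ on $E_j$ and
\[
 u_{j+1}-u_j\in C_c^\infty(E_j),\qquad\|u_{j+1}-u_j\|_{C^1}\leq2^{-j},\qquad
 \Bigl|\frac{|E_{j+1}|}{|E_j|}-\vartheta_j\Bigr|\leq j^{-2}.
\]
We may also arrange that
\begin{equation}\label{eq:stage}
 D^2u_{j+1}>0,\qquad W(\det D^2u_{j+1})\geq\delta_j,\qquad
 \Delta u_{j+1}\geq\lambda t_j\qquad\text{in }E_j.
\end{equation}
Since $\sum\delta_j/j<\infty$, \eqref{eq:weight} implies
\[
 |E_j|\asymp j^{-P},\qquad|E_j\setminus E_{j+1}|\asymp j^{-P-1}.
\]

The functions $u_j$ converge in $C^1$ to a convex function $u$ that equals
$|x|^2/2$ outside $Q$. It satisfies \eqref{eq:MA}, by weak continuity of
Monge--Amp\`ere measures. The contact set of $u$ with any supporting plane is
compact, so it has an extreme point. By Caffarelli's localization theorem
\cite{C1}, it is then a single point. Thus $u$ is strictly convex.

On $E_j\setminus\overline{E_{j+1}}$ we have $u=u_{j+1}$. By \eqref{eq:stage},
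$\Delta u\geq\lambda t_j$ almost everywhere in $E_j$. This gives
$|\{\Delta u>T\}\cap Q|\geq c_0T^{-P}$ for large $T$. For $0\leq\theta<1$, it
also follows from \eqref{eq:stage} that
\[
 \int_QW(f)^\theta(\Delta u)^P\,dx
 \geq C^{-1}\sum_{j\geq j_0}\delta_j^\theta\,j^P\,j^{-P-1}=\infty.
\]
Theorem~\ref{thm:sharp} is proved.\qed

\section{Applications}\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Multiplication of $u$ by $(f_-f_+)^{-1/(2n)}$ reduces the problem to
\eqref{eq:MA} with $\lambda=\sqrt{f_-/f_+}$. By Theorems~\ref{thm:main}
and~\ref{thm:sharp}, all strictly convex solutions lie in
$W^{2,p}_{\mathrm{loc}}$ exactly when $p<P$, that is, when
$\lambda>(p-1)/(p+1)$. For $f_\pm=1\pm\eps$, this condition becomes
$\eps<2p/(p^2+1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:OT}]
Since the target is convex, Caffarelli's theorem \cite{C4} shows that the
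Brenier potential is a strictly convex Alexandrov solution of \eqref{eq:MA}
with $\lambda=\rho_-/\rho_+$. Theorem~\ref{thm:main} gives the assertion.
Exchanging the two densities gives the same conclusion for the inverse map.
\end{proof}

\end{document}
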